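\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\eps{\varepsilon}
\def\ZZ{\mathbb Z}
\def\NN{\mathbb N}
\def\TT{\mathbb T}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\pa{\partial}
\def\na{\nabla}
\def\vphi{\varphi}
\def\T{\mathcal T}
\def\A{\mathcal A}
\def\ov{\overline}
\def\Stab{{\rm Stab}}
\def\qed{\hfill$\square$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Stabilization Time of Activated Random Walk on the Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the stabilization time of activated random walk on the discrete torus passes from linear to exponential in the volume exactly at the critical density of the infinite lattice, in every dimension $d\geq2$ and for every sleep rate. The proof treats the odometer as the solution of a random obstacle problem.
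\end{abstract}

\section{Introduction}

Let $\TT=(\ZZ/L\ZZ)^d$ be the discrete torus, with $n=L^d$ sites, and let $\lambda>0$. In activated random walk, each active particle performs a simple random walk at rate one. When it is alone on its site it falls asleep at rate $\lambda$, and it then stays put until another particle arrives. Given a configuration $\eta$ of active particles, we want to know the size, for large $L$, of
$$\T(\eta)=\mbox{number of jumps made before all the particles are asleep.}$$

On $\ZZ^d$ the model has a critical density $\rho_c=\rho_c(d,\lambda)\in(0,1]$. Starting from independent Poisson numbers of particles with mean $\rho$, every site is almost surely visited finitely often if $\rho<\rho_c$, and infinitely often if $\rho>\rho_c$ (see \cite{R,RSZ,ST}). L. Levine and V. Silvestri \cite[Section 6]{LS} asked whether the torus has a sharp transition at the same point: is the cost of stabilization $O(n)$ at densities below $\rho_c$, and $\exp(\Omega(n))$ at densities above it?

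A fast and a slow phase were first found on the cycle by R. Basu, S. Ganguly, C. Hoffman and J. Richey \cite{BGHR}, in two separate ranges of the parameters. Still for $d=1$, C. Hoffman, T. Johnson and M. Junge \cite{HJJ} proved that the passage from polynomial to exponential time takes place at $\rho_c$, and T. Johnson and J. Richey \cite{JR} bounded the tail of the subcritical odometer. For $d\geq2$, the closest results are those of N. Forien and A. Gaudilli\`ere \cite{FG} and of A. Asselah, N. Forien and A. Gaudilli\`ere \cite{AFG}. They give an exponential lower bound when the sleep rate is small or the density is close to $1$. These conditions do not reach $\rho_c$.

Our purpose is to answer the question for all $d\geq2$ and all $\lambda$. The method comes from the work of L. Caffarelli and A. Mellet \cite{CM} on randomly perforated domains, which builds on \cite{CSW}. There, an effective constant is identified as the critical value of a parameter in an auxiliary obstacle problem. When the solution meets the obstacle often enough it is small on the quadratic scale, and it can be glued to radial profiles around the holes. We view the number of jumps made from each site as the least supersolution of such a problem, with the density as the parameter. Below $\rho_c$ this yields flat correctors. Above $\rho_c$, blocks that hold too many sleeping particles play the part of the holes. If they occurred with non-vanishing probability, their capacity would allow a density larger than $\rho_c$ to stabilize.

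Two things have to be added to this scheme. First, our equation is invariant under the addition of harmonic functions only in law. We therefore replace the subadditive theorem of \cite{CM} by a finite size criterion. Second, we need probabilities that are exponentially small in the volume, and we obtain them by locating the odometer with a small amount of information.

The model and the results are stated in Section \ref{sec:main}. In Section \ref{sec:thm} the theorem is deduced from two propositions. The first is proved in Section \ref{sec:sub}. The second is proved in Section \ref{sec:bounded} for odometers of bounded size, and in Section \ref{sec:general} for odometers that may be exponentially large.

\section{Assumptions and Main result}\label{sec:main}

We work under the following assumptions.
\medskip

{\bf Assumption 1:} We have $d\geq2$ and $0<\lambda<\infty$. Each jump goes to a uniformly chosen nearest neighbor.
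\medskip

{\bf Assumption 2:} All the particles are initially active, and their positions are independent of the randomness that drives the dynamics.
\medskip

We write $|\eta|$ for the number of particles and $\Stab(\eta)$ for the final configuration.

\begin{theorem}\label{thm:1}
(i) Let $\rho<\rho_c$. There is a constant $C$ such that, if $\eta$ consists of $\lfloor\rho n\rfloor$ particles placed independently and uniformly on $\TT$, then
$$\lim_{L\to\infty}\PP(\T(\eta)\leq Cn)=1.$$
(ii) Let $\rho>\rho_c$. There is $c>0$ such that, for $L$ large and for every configuration with $|\eta|\geq\rho n$,
$$\PP(\T(\eta)\leq e^{cn})\leq e^{-cn}.$$
\end{theorem}

\begin{corollary}\label{cor:1}
(i) Add particles one at a time at independent uniform sites of $\TT$, and stabilize after each addition. Let $\tau$ be the number of the first particle that causes at least $f(n)$ jumps. If $f(n)/n\to\infty$ and $\log f(n)=o(n)$, then $\tau/n\to\rho_c$ in probability.

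(ii) Let $\rho>\rho_c$. The total variation distance between the laws of $\Stab(\eta)$ and $\Stab(\eta')$ tends to $0$ as $L\to\infty$, uniformly over configurations with $\rho n\leq|\eta|=|\eta'|\leq n$.

(iii) Let $\rho>\rho_c$. Put one particle on each site of $V=\{1,\dots,L-1\}^d$ and kill the particles that leave $V$. There is $c>0$ such that, for $L$ large, the probability that at least $\rho|V|$ particles remain is at most $e^{-c|V|}$.
\end{corollary}

A few comments are in order. The question in \cite{LS} is phrased with the cost of one added particle. We use the cumulative cost, since a single particle may fall asleep at once at any density. Part (i) of the corollary is the conjecture of \cite[Section 6]{LS} on the concentration of the threshold time. Part (ii) is the conjecture of \cite[Section 7]{LS} that dense stabilized configurations are hard to distinguish. The final configuration in (iii) has the stationary law of the driven-dissipative chain \cite{LL}, so (iii) is a finite volume form of the incompressibility conjecture of \cite[Section 5]{LS}; see \cite{HJJ,JJM} for $d=1$. We do not treat the infinite volume form of that conjecture, nor the case $\rho=\rho_c$.
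\bigskip

We now describe the obstacle problem. Attach to each site $x$ of $\ZZ^d$ or $\TT$ {\it jumps} $J(x,k)$, $k\geq1$, uniform among the neighbors of $x$, and {\it marks} $s(x,k)\in\{0,1\}$, $k\geq0$, equal to $1$ with probability $\lambda/(1+\lambda)$. All these instructions are independent. This is the usual site-wise construction \cite{R}: the mark $s(x,k)$ records whether a sleep instruction lies between the $k$-th and the $(k+1)$-th jump.

Let $V$ be a finite set, $\pa V$ its outer boundary and $\ov V=V\cup\pa V$. From now on a configuration is any function $\eta:V\to\ZZ$, with negative values allowed, and an odometer is any function $w:\ov V\to\NN=\{0,1,\dots\}$. For $x\in V$ we set
$$\eta_w(x)=\eta(x)-w(x)+\sum_{y\sim x}\#\{k\leq w(y)\,;\,J(y,k)=x\},$$
and we say that $w$ is {\it stable} at $x$ if $\eta_w(x)\leq s(x,w(x))$. We use three standard properties. The first two hold because $\eta_w(x)$ is nondecreasing in the values of $w$ at the neighbors of $x$.

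\begin{itemize}
\item[(S1)] Start from $w=0$ and repeatedly raise $w$ by one at a site of $V$ where it is not stable. The result never exceeds an odometer that is stable in $V$. Hence, if there is such an odometer, there is a least one, $u$. For $\eta\geq0$, $u(x)$ is the number of jumps made from $x$ by activated random walk killed outside $V$, and $\eta_u$ is the final configuration \cite{R}.

\item[(S2)] Let $w_i$ be stable in $V_i$, and put $w(x)=\min\{w_i(x)\,;\,x\in\ov V_i\}$. Then $w$ is stable at every $x$ where the minimum is attained by an index with $x\in V_i$. Similarly, if $u$ is a least stable odometer (extended by $0$), $w$ is stable in $W$ and $u\leq w$ on $\pa W$, then $u\leq w$ in $W$.

\item[(S3)] If $w\geq h$, then $w$ is stable for $\eta$ if and only if $w-h$ is stable for $\eta_h$ and the {\it shifted} instructions $J(x,h(x)+k)$, $s(x,h(x)+k)$. We call $h$ {\it adapted} if it is built by raising one site at a time, each choice depending only on the instructions with index at most the current value of $h$, and possibly on independent randomness. We call it {\it blind} if, in addition, the marks are not consulted. If $h$ is blind, the shifted instructions have the original law and are independent of $(h,\eta_h)$.
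\end{itemize}

Let $\Delta f(x)=\frac1{2d}\sum_{y\sim x}(f(y)-f(x))$, so that $\Delta|x|^2=1$. Let $Q_R=\{x\in\ZZ^d\,;\,|x|_\infty\leq R\}$, and let $G_V$ be the inverse of $-\Delta$ in $V$ with zero boundary values. We recall (see \cite{LaLi}) that for $V\subset Q_R$
\begin{equation}\label{eq:green}
G_V(x,y)\leq CR,\qquad G_V1\leq C|V|^{2/d}\leq CR^2,
\end{equation}
and that if $|\psi|\leq T$ and $|\Delta\psi|\leq1$ in $x+Q_r$, with $r\geq1$, then
\begin{equation}\label{eq:grad}
|\psi(y)-\psi(x)|\leq C(T/r+r)\qquad\mbox{for }y\sim x.
\end{equation}
Throughout the paper we write
$$E_R=R^{15/8},\qquad \eps_R=\exp(-R^{1/5}).$$

For a real function $\Phi$ on $\ov V$, consider the event
$$\A(V,\eta,\Phi,M)=\{\mbox{some }w\mbox{ is stable in }V\mbox{ for }\eta\mbox{ and satisfies }|w-\Phi|\leq M\mbox{ on }\ov V\}.$$
The difference $w-\Phi$ is our corrector. We say that $\rho\in[0,2]$ is {\it admissible} if, for all large $r$,
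$$\PP\big(\A(V,\eta,\Phi,r^{19/10})\big)\geq1-\exp(-r^{1/6})$$
whenever $V$ lies in a translate of $Q_r$, $0\leq\Phi\leq r^{5/2}$ and $\eta+\Delta\Phi\leq\rho$ in $V$. The theorem rests on the next two statements.

\begin{proposition}\label{prop:1}
Every $\rho\in[0,\rho_c)$ is admissible.
\end{proposition}

\begin{proposition}\label{prop:2}
Let $\rho>\rho_c$. There is $c>0$ such that the following holds for $L$ large and for every $\eta:\TT\to\ZZ$ with $\sum\eta\geq\rho n$. The probability that the least stable odometer $u$ on $\TT$ exists and satisfies $\max u\leq e^{cn}$ and $\eta_u\geq0$ is at most $e^{-cn}$.
\end{proposition}

\section{Proof of Theorem \ref{thm:1}}\label{sec:thm}

Part (ii) follows from Proposition \ref{prop:2}, since $\T=\sum u$. For part (i) we need a lemma. On $\ZZ^d$, let $u_\infty$ denote the supremum over finite sets $V$ of the least odometers stable in $V$.

\begin{lemma}\label{lem:tail}
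Let $\rho'$ be admissible, let $0<\rho<\rho'$, and let the $\eta(x)$ be independent Poisson variables with mean $\rho$.

(i) On $\ZZ^d$ we have $\PP(u_\infty(0)>t)\leq C\exp(-t^{1/12})$. In particular $\rho'\leq\rho_c$.

(ii) On $\TT$ we have $\T(\eta)\leq Cn$ with probability tending to $1$.
\end{lemma}

If $\rho<\rho''<\rho_c$, then $\lfloor\rho n\rfloor$ uniform particles can be coupled below a Poisson field of mean $\rho''$ with probability tending to $1$. Since $\T$ is monotone in $\eta$, Theorem \ref{thm:1}(i) follows from Proposition \ref{prop:1} and Lemma \ref{lem:tail}(ii). \qed

{\bf Proof of Lemma \ref{lem:tail}:}
Let $V=z+Q_r$ and $\vphi=-G_V(\eta-\rho)$, so that $\eta=\rho+\Delta\vphi$ in $V$. By \eqref{eq:green} we have $G_V\leq Cr$ and $\sum_yG_V(x,y)^2\leq Cr^3$. The Chernoff bound then gives, for $r$ large,
\begin{equation}\label{eq:poisson}
\PP(\max|\vphi|>E_r)\leq\eps_r.
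\end{equation}
Call $(z,r)$ {\it good} if there is an odometer $w_{z,r}$, stable in $z+Q_r$, with
$$\big|w_{z,r}(x)-r^{-1/20}|x-z|^2\big|\leq2r^{19/10}\qquad\mbox{on }z+\ov Q_r.$$
We apply admissibility, conditionally on $\eta$, with $\Phi=r^{-1/20}|x-z|^2-\vphi+E_r$. It shows that $(z,r)$ is good with probability at least $1-2\exp(-r^{1/6})$ when $r\geq r_0$. Below, $r$ ranges over the powers of $2$ larger than $r_0$.

If $(z,r)$ and $(z,2r)$ are both good, then on $\pa(z+Q_r)$
$$w_{z,r}-w_{z,2r}\geq(1-2^{-1/20})r^{39/20}-Cr^{19/10}>0.$$
By (S2), a least stable odometer that lies below $w_{z,2r}$ therefore lies below $w_{z,r}$ as well.

On $\ZZ^d$, the least odometer of a finite set vanishes on $\pa Q_r$ for $r$ large. Descending through the scales, we find that $u_\infty(0)\leq2r^{19/10}$ as soon as $(0,r')$ is good for all $r'\geq r$. This gives (i).

On $\TT$, let $r_L$ be the largest power of $2$ with $2r_L+3\leq L$. With probability tending to $1$, $(z,r_L)$ is good for every $z$. For $x\in\pa(z+Q_{r_L})$ we then have $w_{z,r_L}(x)>w_{x,r_L}(x)$. By (S2) the minimum of these functions is stable on $\TT$, so $u$ lies below each of them. Descending again,
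$$u(z)\leq Y(z):=C+C\sum_{r\leq r_L}r^2\,1_{\{(z,r)\mbox{\scriptsize\ is not good}\}}.$$
The mean of $Y(z)$ is bounded. Whether $(z,r)$ is good depends only on the data in $z+\ov Q_r$. Hence the standard deviation of $\sum_zY(z)$ is at most
$$C\sum_rr^2\big(nr^de^{-r^{1/6}}\big)^{1/2}\leq C\sqrt n,$$
and (ii) follows from Chebyshev's inequality. \qed

{\bf Proof of Corollary \ref{cor:1}:}
(i) By the abelian property, the first $k$ particles cause together $\T(\eta)$ jumps, where $\eta$ is formed by these $k$ particles. Apply Theorem \ref{thm:1} at densities slightly below and slightly above $\rho_c$.

(ii) With probability tending to $1$, for all neighbors $x\sim y$ and all $k\geq n^2$, at least $k/4d$ of the first $k$ jumps from $y$ go to $x$. On this event, $u(y)\geq n^2$ implies $u(x)\geq u(y)/8d$, because $\eta\geq0$ and $\eta_u(x)\leq1$. Since $d\geq2$, Theorem \ref{thm:1}(ii) gives
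$$\min u\geq(8d)^{-dL}e^{cn}/n\geq2nL^3$$
with probability tending to $1$.

Now use the jumps to move each particle along a continuous time random walk for a time $L^3$, ignoring the marks. This defines a blind odometer $h$, and $h\leq2nL^3$ with probability tending to $1$. When $h\leq u$, (S3) shows that $\Stab(\eta)$ is the stabilization of $\eta_h$ by the shifted instructions. Finally, the law of $\eta_h$ is within $o(1)$ of that of $|\eta|$ independent uniform particles, whatever $\eta$ is.

(iii) Regard $V$ as the set of sites of $\TT$ with no zero coordinate. Let $u$ be the odometer, extended by $0$, and let $\nu(x)$ be the number of particles killed at $x\notin V$. Then $u$ is the least stable odometer on $\TT$ for the configuration $\eta=1_V-\nu$. Moreover $\eta_u\geq0$, and $\sum\eta$ is the number of remaining particles. The function $\nu$ takes at most $(n+1)^{dL^{d-1}}=e^{o(n)}$ values, and we apply Proposition \ref{prop:2} to each of them, at a density between $\rho_c$ and $\rho$. It remains to note that $\PP(\max u>e^{cn})\leq CL^2ne^{-cn}$ by Markov's inequality. \qed

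\section{Proof of Proposition \ref{prop:1}}\label{sec:sub}

\subsection{The auxiliary obstacle problem}

Define the noise $e_w$ of an odometer, which does not depend on $\eta$, by
$$\eta_w=\eta+\Delta w+e_w.$$
We write $\|\na\psi\|^2=\sum_y\sum_{x\sim y}(\psi(x)-\psi(y))^2$.

\begin{lemma}\label{lem:noise}
Let $h\leq H$ be adapted and let $\psi$ be a deterministic function supported in $V$. Then
\begin{equation}\label{eq:azuma}
\PP\big(\langle\psi,e_h\rangle\geq a\big)\leq\exp\Big(-\frac{a^2}{2H\|\na\psi\|^2}\Big)\qquad\mbox{for }a>0.
\end{equation}
If $V\subset Q_R$, $H\leq4R^{5/2}$ and $R$ is large, then $\PP(\max|G_Ve_h|>E_R)\leq\eps_R$.
\end{lemma}

{\bf Proof:} We have
$$\langle\psi,e_h\rangle=\sum_y\sum_{k\leq h(y)}\big[\psi(J(y,k))-\psi(y)-\Delta\psi(y)\big].$$
Taken in the order in which $h$ is built, the terms are martingale differences. A term at $y$ lies in an interval of length $2\max_{x\sim y}|\psi(x)-\psi(y)|$, and there are at most $H$ such terms. So \eqref{eq:azuma} is the Azuma--Hoeffding inequality. For $\psi=\pm G_V(x,\cdot)$ we have $\|\na\psi\|^2=4dG_V(x,x)\leq CR$. The right-hand side of \eqref{eq:azuma} with $a=E_R$ is then at most $\exp(-cR^{1/4})$, and we sum over $x$. \qed

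The next lemma says that the probability of $\A(V,\eta,\Phi,M)$ essentially depends only on the density $\eta+\Delta\Phi$. Its second step is a quantitative version of the embedding procedure of L. Rolla, V. Sidoravicius and O. Zindy \cite{RSZ}.

\begin{lemma}\label{lem:comp}
Let $R$ be large and let $V$ lie in a translate of $Q_R$. Assume that $|\Phi|$, $\Phi'$ and $M$ take values in $[0,R^{5/2}]$, and that $\eta'+\Delta\Phi'\leq\eta+\Delta\Phi$ in $V$. Then
$$\PP\big(\A(V,\eta',\Phi',4M+5E_R)\big)\geq\PP\big(\A(V,\eta,\Phi,M)\big)-2\eps_R.$$
\end{lemma}

{\bf Proof:} Write $E=E_R$ and $P=\PP(\A(V,\eta,\Phi,M))$. We may assume $P>0$, so that $\Phi+M\geq0$.

{\it Step 1:} For a configuration $\xi$, let $\beta(\xi)$ be the probability that some odometer bounded by $2M$ is stable in $V$ for $\xi$. Put $g=\max(\lceil\Phi-M\rceil,0)$. If $w$ is stable and $|w-\Phi|\leq M$, then $0\leq w-g\leq2M$. So (S3) gives $P\leq\EE\,\beta(\eta_g)$.

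We have $\eta_g=\eta+\Delta(g+Z)$ with $Z=-G_Ve_g$. By Lemma \ref{lem:noise}, there is a realization $(\xi,Z)$ of $(\eta_g,Z)$ with $|Z|\leq E$ and $\beta(\xi)\geq P-\eps_R$. We fix it, and regard it as deterministic from now on. Since $|g-\Phi|\leq M+1$, the function
$$\Psi=\Phi'+(g+Z-\Phi)+M+1+E$$
satisfies
$$\Phi'\leq\Psi\leq\Phi'+2(M+1+E),\qquad\eta'+\Delta\Psi\leq\xi\quad\mbox{in }V.$$

{\it Step 2:} We solve the obstacle problem
$$\inf\big\{h\,;\,h\geq\lceil\Psi\rceil\mbox{ on }\ov V,\ \eta'_h\leq\xi\mbox{ in }V\big\}.$$
Start from $h=\lceil\Psi\rceil$ and raise $h$ at the sites of $V$ where $\eta'_h>\xi$, but never above $\Psi+2E+3$. The resulting odometer is blind. With probability at least $1-\eps_R$, the function $Z'=-G_Ve_h$ satisfies $|Z'|\leq E$.

At a site that has been raised we have $\eta'_h\geq\xi$, and therefore $\Delta(h+Z'-\Psi)\geq0$. On the contact set $\{h=\lceil\Psi\rceil\}$, which contains $\pa V$, we have $h+Z'-\Psi\leq1+E$. The maximum principle gives $h\leq\Psi+1+2E$. The upper limit thus played no role, and $\eta'_h\leq\xi$ in $V$.

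{\it Step 3:} Independently of Step 2, with probability $\beta(\xi)$ some $w\leq2M$ is stable for $\xi$ and the shifted instructions. It is then stable for $\eta'_h$. So $h+w$ is stable for $\eta'$, and $0\leq h+w-\Phi'\leq4M+4E+3$. \qed

\subsection{A finite size criterion}

For $\rho\in[0,2]$ we introduce
$$F(R,\rho,M)=1-\PP\big(\A(Q_R,0,\rho|x|^2,M)\big).$$
Let $V$ lie in a translate of $Q_R$, let $0\leq\Phi\leq R^{5/2}$, and assume that $\eta+\Delta\Phi\leq\rho$ in $V$. Lemma \ref{lem:comp} gives, for $R$ large and $M\leq R^{5/2}$,
\begin{equation}\label{eq:transfer}
\PP\big(\A(V,\eta,\Phi,4M+5E_R)\big)\geq1-F(R,\rho,M)-2\eps_R.
\end{equation}

\begin{lemma}\label{lem:fsc}
There are positive constants $c_0$, $C_0$, $R_0$, depending only on $d$, with the following property. If $R\geq R_0$, $M\leq R^2$ and $F(R,\rho,M)\leq c_0$, then every nonnegative
$$\rho'<\rho-C_0\big(M/R^2+R^{-1/8}\big)$$
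is admissible.
\end{lemma}

{\bf Proof:} In the first two steps $R$ is large and $M\leq CR^2$.

{\it Step 1:} Let $M_1=4M+5E_R$ and $\tau=3M_1/R^2$, and assume $\tau\leq\rho$. We claim that
\begin{equation}\label{eq:glue}
F(32R,\rho-\tau,2M_1)\leq C\big(F(R,\rho,M)+\eps_R\big).
\end{equation}
Choose at most $C$ points $z\in Q_{33R}$ such that every site of $\ov Q_{32R}$ is within distance $R/2$ of one of them. The function $\Phi_z=(\rho-\tau)|x|^2+\tau|x-z|^2$ has Laplacian $\rho$. By \eqref{eq:transfer}, outside an event whose probability is bounded by the right-hand side of \eqref{eq:glue}, each box $z+Q_R$ carries an odometer $w_z$, stable for the zero configuration, with $|w_z-\Phi_z|\leq M_1$.

On $\pa(z+Q_R)$ we have $w_z-(\rho-\tau)|x|^2\geq2M_1$. Within distance $R/2$ of $z$, the same quantity is at most $7M_1/4$. By (S2), $\min_zw_z$ is stable in $Q_{32R}$, and it is within $2M_1$ of $(\rho-\tau)|x|^2$ on $\ov Q_{32R}$.

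{\it Step 2:} With $F=F(R,\rho,M)$, we claim that
\begin{equation}\label{eq:square}
F(R,\rho,5M+8E_R)\leq F\,(F+2\eps_R)+\eps_R.
\end{equation}
Let $\Phi=\rho|x|^2$ and $g=\lfloor\Phi+M\rfloor+1$. Condition on the jumps with index at most $g$ and on the marks with index less than $g$. They determine whether $\A(Q_R,0,\Phi,M)$ occurs. They also determine the configuration $\xi=\Delta(g+Z)$ produced by $g$ from the zero configuration, where $Z=-G_{Q_R}e_g$.

With probability at least $1-\eps_R$ we have $|Z|\leq E_R$. Then $\Phi'=\Phi-g-Z+M+1+E_R$ takes values in $[0,1+2E_R]$, and $\xi+\Delta\Phi'=\rho$. We apply \eqref{eq:transfer} to the shifted instructions. With conditional probability at least $1-F-2\eps_R$, some $w\leq4M+7E_R+1$ is stable for $\xi$. Then $g+w$ is stable for the zero configuration and is within $5M+8E_R$ of $\Phi$. The event measured by the left-hand side of \eqref{eq:square} requires both attempts to fail, and the claim follows.

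{\it Step 3:} Let $R^{(k)}=32^kR$, and abbreviate $E_k=E_{R^{(k)}}$ and $\eps_k=\eps_{R^{(k)}}$. Note that $\eps_{k+1}=\eps_k^2$. Starting from $M^{(0)}=M$ and $\rho^{(0)}=\rho$, set
$$M^{(k+1)}=40M^{(k)}+58E_{k+1},\qquad\rho^{(k+1)}=\rho^{(k)}-3\,\frac{4M^{(k)}+5E_k}{(R^{(k)})^2}.$$
Since $32^{15/8}\geq80$, we have $M^{(k)}/E_k\leq2^{-k}M/E_0+116$. The total decrease of $\rho^{(k)}$ is therefore at most $C_0(M/R^2+R^{-1/8})$, and $\rho^{(k)}>\rho'$ for all $k$.

Put $y_k=F(R^{(k)},\rho^{(k)},M^{(k)})+\eps_k$. Applying \eqref{eq:glue}, and then \eqref{eq:square} at scale $R^{(k+1)}$, we get $y_{k+1}\leq Cy_k^2$. If $c_0$ is small and $R_0$ is large, it follows that $y_k\leq2^{-2^k}$, where $2^k=(R^{(k)}/R)^{1/5}$. Given a large $r$, we use \eqref{eq:transfer} at the first scale $R^{(k)}\geq r$. The tolerance is $O(r^{15/8})$ and the probability of failure is $O(\exp(-cr^{1/5}))$, with constants that may depend on $R$. Hence $\rho'$ is admissible. \qed

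\subsection{Proof of Proposition \ref{prop:1}}

By Lemma \ref{lem:fsc}, it suffices to prove that
\begin{equation}\label{eq:flat}
\lim_{R\to\infty}F(R,\rho,\delta R^2)=0\qquad\mbox{for all }0<\rho<\rho_c\mbox{ and }\delta>0.
\end{equation}
As in \cite{CM}, we show that an odometer which stays near the obstacle on a large set must be flat.

Let $\eta$ be a Poisson field with mean $\rho$, and let $V=Q_R$. Run the procedure (S1) in $V$ without ever exceeding the height $R^{5/2}$. The result $h$ is adapted, and it satisfies $h\leq u_\infty$ and $\eta_h\geq0$. Since $\rho<\rho_c$, the stationary field $u_\infty$ is finite. The set $W=\{h>R\}$ therefore has $|W|=o(R^d)$ in probability.

Let $\vphi$ be as in \eqref{eq:poisson} and let $Z=-G_Ve_h$. With probability tending to $1$, both are bounded by $E_R$. The function $v=h+Z+\vphi$ satisfies $\Delta v=\eta_h-\rho\geq-1$ in $W$, and $v\leq R+2E_R$ outside $W$. By the maximum principle and \eqref{eq:green},
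$$\max h\leq R+4E_R+C|W|^{2/d}=o(R^2)\qquad\mbox{in probability.}$$
In particular the height $R^{5/2}$ is not reached, and $h$ is stable. So we can fix, for each $R$, a realization of $\eta$ with $|\vphi|\leq E_R$ in such a way that $\PP(\A(V,\eta,-\vphi,\delta R^2/5))\to1$. Since $\eta-\Delta\vphi=\rho$, Lemma \ref{lem:comp} gives \eqref{eq:flat}. \qed

\section{Proof of Proposition \ref{prop:2}: Bounded odometers}\label{sec:bounded}

\subsection{Dense blocks}

Let $a\in(0,1)$. We say that a pair $(\eta,\Phi)$ is {\it $a$-dense} in $V=z+Q_\ell$ if $|\Phi|\leq\ell^{5/2}$ on $\ov V$ and the function $\zeta=\eta+\Delta\Phi$ satisfies
$$0\leq\zeta\leq1\quad\mbox{in }V,\qquad G_V(\zeta-\rho_c)(z)\geq a\ell^2.$$

\begin{lemma}\label{lem:dense}
Let $\delta=a/80$, and let $q(\ell)$ be the supremum of $\PP(\A(Q_\ell,\eta,\Phi,\delta\ell^2))$ over all $a$-dense pairs. Then $q(\ell)\to0$ as $\ell\to\infty$.
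\end{lemma}

In the proof we hang a supersolution on a sparse set of favorable blocks. N. Dirr, P. Dondl and M. Scheutzow \cite{DDS} used a construction of this kind to pin interfaces.
\medskip

{\bf Proof:} Suppose that, along a sequence $\ell\to\infty$, there are $a$-dense pairs for which this probability is at least $b>0$. We will find an admissible density larger than $\rho_c$, in contradiction with Lemma \ref{lem:tail}(i).

The function $\Psi=-G_{Q_\ell}(\zeta-\rho_c)$ vanishes on $\pa Q_\ell$ and satisfies $\Psi(0)\leq-a\ell^2$. By \eqref{eq:green} and \eqref{eq:grad}, we have $|\Psi|\leq C\ell^2$, and there is $\theta=\theta(a,d)\in(0,1/2)$ such that
$$\Psi(x)\leq-\tfrac34a\ell^2\qquad\mbox{for }|x|\leq\theta\ell.$$
Let $K$ be a large integer, to be fixed before $\ell\to\infty$, and set
$$N=K^{d+2},\qquad R=N\ell,\qquad\beta=\frac a8\Big(\frac\theta2\Big)^d,\qquad\kappa=\frac\beta{3N}.$$
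We approximate $\Phi_0=(\rho_c+\kappa)|x|^2+C_1\ell^2$ by an odometer that is stable in $Q_R$ for the zero configuration. The constant $C_1=C_1(d)$ is chosen so that all the profiles below are nonnegative. The centers $z$ range over $3\ell\ZZ^d\cap Q_{2R}$.

{\it Step 1: The holes.} The function $\Phi_z=\Phi_0+\Psi(x-z)-\kappa|x-z|^2$ has Laplacian $\zeta(x-z)$ in $z+Q_\ell$. Call $z$ a {\it hole} if $\A(z+Q_\ell,0,\Phi_z,a\ell^2/16)$ occurs, and let $w_z$ be a corresponding odometer. These events are independent. By Lemma \ref{lem:comp}, each has probability at least $b/2$ for $\ell$ large. If $K$ is large, a hole satisfies
\begin{equation}\label{eq:hole}
w_z-\Phi_0\geq-\tfrac18a\ell^2\ \mbox{ on }\pa(z+Q_\ell),\qquad w_z-\Phi_0\leq-\tfrac{11}{16}a\ell^2\ \mbox{ for }|x-z|\leq\theta\ell.
\end{equation}
Cover $\ov Q_R$ by at most $CN^d$ cubes of diameter at most $K\ell/2$, each containing at least $cK^d$ centers. With probability at least $1-CN^d(1-b/2)^{cK^d}$, each cube contains a hole.

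{\it Step 2: The radial profiles.} Let $g(r)=-a/4-\beta r^{-d}$. This function is strictly increasing, and $-3a/8\leq g<-a/4$ for $r\geq\theta/2$. In the annulus
$$V_z=\{x\,;\,\theta\ell/2\leq|x-z|\leq K\ell\}$$
we have, uniformly as $\ell\to\infty$,
$$\Delta\big[\ell^2g(|x-z|/\ell)\big]=-\beta\,(|x-z|/\ell)^{-d-2}+o(1)\leq-3\kappa+o(1).$$
For $K$ large, $\rho_c-\kappa$ is positive, and it is admissible by Proposition \ref{prop:1}. So, with probability tending to $1$, every $V_z$ carries a stable odometer $w'_z$ with
\begin{equation}\label{eq:annulus}
w'_z=\Phi_0+\ell^2g(|x-z|/\ell)+o(\ell^2)\qquad\mbox{on }\ov V_z.
\end{equation}

{\it Step 3: Gluing.} Let $w$ be the minimum of the functions $w_z$ and $w'_z$ over all the holes $z$. It is defined on $\ov Q_R$. We check that at a site $x\in Q_R$ the minimum is not attained on the boundary of a piece.

If $x\in\pa(z+Q_\ell)$, then $x\in V_z$, and $w'_z(x)<w_z(x)$ by \eqref{eq:hole} and \eqref{eq:annulus}. If $x$ is on the inner boundary of $V_z$, the same inequalities give $w_z(x)<w'_z(x)$. Finally, let $x$ be on the outer boundary of $V_z$, so that $w'_z(x)-\Phi_0(x)\geq\ell^2g(K)-o(\ell^2)$. There is a hole $y$ with $|x-y|\leq K\ell/2$. If $x\in V_y$, then $w'_y(x)-\Phi_0(x)\leq\ell^2g(K/2)+o(\ell^2)$. Otherwise $w_y(x)-\Phi_0(x)\leq-\frac{11}{16}a\ell^2$. In both cases $w(x)<w'_z(x)$.

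By (S2), $w$ is stable in $Q_R$. All the pieces are within $C\ell^2$ of $\Phi_0$, and so
$$F(R,\rho_c+\kappa,C_2\ell^2)\leq CN^d(1-b/2)^{cK^d}+o(1),\qquad C_2=C_2(d).$$
We now fix $K$ so large that the first term on the right is less than $c_0/2$ and that $C_0C_2/N^2<\kappa/4$. This is possible because $\kappa=\beta/3N$. For $\ell$ large, Lemma \ref{lem:fsc} shows that $\rho_c+\kappa/2$ is admissible, which is the desired contradiction. \qed

\subsection{Counting the profiles}

We have no rate of decay for $q(\ell)$. A union bound over the possible shapes of the odometer can therefore afford only a bounded number of choices per block. This is provided by the following entropy estimate of Kolmogorov--Tikhomirov type, which is proved in the Appendix.

\begin{lemma}\label{lem:entropy}
Let $A\geq1$, and let $\mathcal G$ be the set of functions $g$ on $\ov Q_{4R}$ with $|g|\leq AR^2$ and $0\leq\Delta g\leq1$ in $Q_{4R}$. There is $C=C(A,d)$ such that, for $C\leq T\leq R^2$, some subset $\mathcal N\subset\mathcal G$ with $\log|\mathcal N|\leq C(R/\sqrt T)^d$ approximates every element of $\mathcal G$ within $T$ on $Q_{2R}$.
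\end{lemma}

We can now treat the bounded case.

\begin{lemma}\label{lem:bounded}
Let $\rho>\rho_c$. The following holds if $R$ is large, $L$ is large in terms of $R$, and $\xi:\TT\to\ZZ$ satisfies $\sum\xi\geq\rho n$. The probability that the least stable odometer $f$ for $\xi$ exists and satisfies $f\leq R^2$ and $\xi_f\geq0$ is at most $2\exp(-nR^{-d+1/10})$.
\end{lemma}

{\bf Proof:} We may assume $\rho\leq1$, since otherwise the event is empty. Let
$$\alpha=\rho-\rho_c,\qquad a=\alpha/4,\qquad\delta=a/80,\qquad\ell=\lfloor R^{19/20}\rfloor.$$
Constants may depend on $\alpha$, but not on $R$ or $L$. We define $f$ on the whole probability space by running (S1) without exceeding $R^2$. It is adapted, and on the event of the lemma it is the least stable odometer. On that event, $\zeta=\xi_f$ takes values in $\{0,1\}$ and $\sum\zeta\geq\rho n$.

{\it Step 1: Dense sites.} Let $m=G_{Q_\ell}1(0)\geq\ell^2$. The quantity $G_{z+Q_\ell}(\zeta-\rho_c)(z)$ is at most $m$, and its average over $z\in\TT$ is at least $\alpha m$. Hence at least $\alpha n/2$ sites $z$ satisfy
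\begin{equation}\label{eq:densesite}
G_{z+Q_\ell}(\zeta-\rho_c)(z)\geq\alpha m/2\geq2a\ell^2.
\end{equation}

{\it Step 2: The noise.} Cover $\TT$ by at most $Cn/R^d$ boxes $z_i+Q_R$, in such a way that the boxes $B_i=z_i+Q_{4R}$ and their closures have bounded overlap. Assign to each site $z$ an index $i(z)$ with $z\in z_{i(z)}+Q_R$. Call $i$ {\it bad} if $\max|G_{B_i}e_f|>E_R$, and let $N=\lceil\alpha n/(4|Q_R|)\rceil$.

If there are $N$ bad indices, then $\langle\psi,e_f\rangle\geq NE_R$ for some sum $\psi$ of $N$ functions $\pm G_{B_i}(x_i,\cdot)$ with distinct indices. There are at most $2^{Cn/R^d}(CR^d)^N$ such sums, and each has $\|\na\psi\|^2\leq CNR$. By \eqref{eq:azuma} with $H=R^2$, the probability that there are $N$ bad indices is at most
$$2^{Cn/R^d}(CR^d)^N\exp(-cNR^{3/4})\leq\exp(-nR^{-d+1/2}).$$
Otherwise, at least $\alpha n/4$ sites $z$ satisfy \eqref{eq:densesite} and have an index $i(z)$ that is not bad. We call these sites {\it selected}.

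{\it Step 3: The profiles.} On $\ov B_i$ we write
$$f=G_{B_i}\xi+G_{B_i}e_f+g_i.$$
Then $\Delta g_i=\zeta$ in $B_i$ and $g_i=f$ on $\pa B_i$, so $|g_i|\leq CR^2$. Lemma \ref{lem:entropy}, with $T=\delta\ell^2/2$, gives an approximation $g_i'$ of $g_i$ on $z_i+Q_{2R}$. There are at most $\exp(Cn/\ell^d)$ possibilities for the whole family $(g_i')$. Put $\Phi_i=G_{B_i}\xi+g_i'$.

Let $z$ be selected, let $i=i(z)$ and $V=z+Q_\ell$. For $R$ large, we have on $\ov V$
$$|f-\Phi_i|\leq E_R+\delta\ell^2/2\leq\delta\ell^2,\qquad|\Phi_i|\leq2R^2\leq\ell^{5/2}.$$
Moreover $\xi+\Delta\Phi_i=\Delta g_i'\in[0,1]$, and the maximum principle gives
$$|G_V(\Delta g_i'-\zeta)|\leq2\max_{\ov V}|g_i'-g_i|\leq a\ell^2.$$
Thus $(\xi,\Phi_i)$ is $a$-dense in $V$, and $\A(V,\xi,\Phi_i,\delta\ell^2)$ occurs.

{\it Step 4: The union bound.} Divide $\TT$ into rectangular cells with sides between $3\ell$ and $6\ell$, and group the sites according to their position relative to the lower corner of their cell. This gives at most $(6\ell)^d$ classes. Each has at most $n/\ell^d$ sites, and within a class the sets $z+\ov Q_\ell$ are disjoint. Some class contains at least $cn/\ell^d$ selected sites.

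Fix the family $(g_i')$, the class, and a subset of at least $cn/\ell^d$ sites of the class at which the pair $(\xi,\Phi_{i(z)})$ is $a$-dense. These data are deterministic, so the corresponding events $\A$ are independent, each with probability at most $q(\ell)$. The total probability is at most
$$(6\ell)^d\exp(Cn/\ell^d)\,q(\ell)^{cn/\ell^d}.$$
By Lemma \ref{lem:dense}, this is less than $\exp(-n/\ell^d)$ when $R$, and then $L$, are large. Since $\ell^{-d}\geq R^{-d+1/10}$, the lemma follows. \qed

\section{Proof of Proposition \ref{prop:2}: General case}\label{sec:general}

We reduce the general case to the previous one by showing that $u$ lies just above one member of a small family of blind odometers. The idea of replacing an unknown object by a short description of a set that contains it is familiar from the container method of D. Kleitman and K. Winston \cite{KW}.

\begin{lemma}\label{lem:container}
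Let $R$ be large and $\sigma=R^{-d+1/100}$. There is $c_1>0$ such that, for $L$ large and every $\eta:\TT\to\ZZ$, there is a family $\mathcal H$ of at most $e^{\sigma n}$ blind odometers, indexed by a deterministic set, with the following property. With probability at least $1-e^{-\sigma n}$, every odometer $w\leq e^{c_1n}$ with $0\leq\eta_w\leq1$ satisfies
$$h\leq w\leq h+R^2\qquad\mbox{for some }h\in\mathcal H.$$
\end{lemma}

{\bf Proof:} Let $\gamma=1/(1200d)$, so that $\sigma=(R^2)^{-d/2+6d\gamma}$. Let $P_t=e^{t\Delta}$ and $K_t=\int_0^tP_s\,ds$, and let $p_t$, $k_t$ be their convolution kernels on $\TT$. For a unit vector $v$ we have
\begin{equation}\label{eq:heat}
\|p_t(\cdot-v)-p_t\|_{\ell^1}\leq Ct^{-1/2}.
\end{equation}
Indeed, on $\ZZ^d$ the kernel is a product of unimodal one-dimensional kernels bounded by $Ct^{-1/2}$, and the estimate passes to the torus. Hence $W_t=\sum_v|k_t(\cdot-v)-k_t|$ satisfies $\|W_t\|_{\ell^1}\leq C\sqrt t$.

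Let $T\geq R^2$ and $T'=T^{1-\gamma}$, and let $h$ be a blind odometer. We first explain how to improve an inequality $h\leq w\leq h+T$ to $h'\leq w\leq h'+T'$.

{\it Step 1: The noise.} For a unit vector $v$, let
$$m_v(y,k)=\#\{h(y)<i\leq h(y)+k\,;\,J(y,i)=y+v\}-\frac k{2d},$$
and let $X(y)=T^{-1/2}\max_v\max_{k\leq T}|m_v(y,k)|$. By (S3) the $X(y)$ are independent. Hoeffding's maximal inequality gives $\PP(X(y)>x)\leq4de^{-2x^2}$. Therefore $Y=X1_{\{X>T^\gamma\}}$ satisfies
$$\EE\,e^{Y(y)^2}\leq1+8d\exp(-T^{2\gamma})\leq e^\sigma$$
for $R$ large. With probability at least $1-e^{-3\sigma n}$, we thus have
\begin{equation}\label{eq:Y}
\sum_yY(y)^2\leq4\sigma n.
\end{equation}

{\it Step 2: Prediction.} Assume \eqref{eq:Y}. Let $w$ be any odometer with $h\leq w\leq h+T$ and $0\leq\eta_w\leq1$, and put $f=w-h$. Since $\sum_vm_v=0$, we have $\eta_w=\eta_h+\Delta f+e$ with
$$e(x)=\sum_v\big[m_v(x-v,f(x-v))-m_v(x,f(x))\big].$$
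Take $t=T^{1-6\gamma}$. The identity $P_tf-f=K_t\Delta f$ becomes
\begin{equation}\label{eq:predict}
f=K_t\eta_h+P_tf-K_t\eta_w+K_te.
\end{equation}
The first term on the right is known once $h$ has been built. We consider the other three in turn.

By \eqref{eq:heat}, $P_tf$ varies by at most $CT^{1/2+3\gamma}$ between neighbors. Fix a partition of $\TT$ into at most $C(nT^{-d/2+5d\gamma}+1)$ cells of diameter at most $CT^{1/2-5\gamma}$. Then $P_tf$ is within $CT^{1-2\gamma}$ of a function $S$ that is constant on each cell and takes integer values in $[0,T]$.

Next, $0\leq K_t\eta_w\leq t$.

Finally,
$$|K_te|\leq\sqrt T\,W_t*X\leq CT^{1-2\gamma}+\sqrt T\,W_t*Y.$$
Young's inequality and \eqref{eq:Y} give $\|\sqrt T\,W_t*Y\|_{\ell^2}^2\leq CT^{2-6\gamma}\sigma n$. So the set $B$ where $\sqrt T\,W_t*Y>T'/8$ has at most $\theta n$ sites, with $\theta=CT^{-4\gamma}\sigma$.

For $R$ large, we conclude from \eqref{eq:predict} that
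$$|f-K_t\eta_h-S|\leq T'/4\qquad\mbox{outside }B.$$

{\it Step 3: Refinement.} Call {\it record} a triple $(S,B,f_B)$, where $S$ is a step function as above, $|B|\leq\theta n$, and $f_B$ is an integer function on $B$ with values in $[0,T]$. To each record we associate
$$h'=h+f_B\quad\mbox{on }B,\qquad h'=h+\max\big(\lceil K_t\eta_h+S-T'/4\rceil,0\big)\quad\mbox{outside }B.$$
For a fixed record, $h'\geq h$ is determined by the jumps used to build $h$, so it is blind. By Step 2, when \eqref{eq:Y} holds, every $w$ as above satisfies $h'\leq w\leq h'+T'$ for some record.

There are at most $(e(T+1)/\theta)^{\theta n}$ choices of $(B,f_B)$, and $\log(1/\theta)\leq C\log T$. The logarithm of the number of records is therefore at most
\begin{equation}\label{eq:records}
C\big(nT^{-d/2+5d\gamma}+1+\sigma nT^{-4\gamma}\big)\log T,\qquad C=C(d).
\end{equation}

{\it Step 4: Iteration.} Let $T_0=R^2$ and $T_{j+1}=T_j^{1/(1-\gamma)}$. Let $j^*$ be the first index with $T_{j^*}\geq e^{c_1n}$. For $L$ large we have $j^*\leq C\log n$ and $\sum_{j\leq j^*}\log T_j\leq2c_1n/\gamma$. Starting from $h=0$, we refine successively with $T=T_{j^*},\dots,T_1$. Let $\mathcal H$ be the family obtained from all the sequences of records.

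Sum \eqref{eq:records} over these scales. If $R$ is large, the first and third terms contribute at most $\sigma n/3$ each. If $c_1$ is a small multiple of $\sigma$, so does the second. There are thus at most $e^{\sigma n}$ sequences of records of any given length. The probability that \eqref{eq:Y} fails for one of the odometers met in the construction is at most $j^*e^{\sigma n}e^{-3\sigma n}\leq e^{-\sigma n}$. Outside this event, Step 3 applies at every scale, and the lemma follows. \qed

{\bf Proof of Proposition \ref{prop:2}:}
Fix $R$ so large that Lemmas \ref{lem:bounded} and \ref{lem:container} apply and that $R^{-d+1/10}\geq2\sigma$. Suppose that $u\leq e^{c_1n}$ and $\eta_u\geq0$. Since $u$ is stable, we also have $\eta_u\leq1$. Outside an event of probability $e^{-\sigma n}$, there is then $h\in\mathcal H$ with $h\leq u\leq h+R^2$. By (S3), $u-h$ is the least stable odometer for $\xi=\eta_h$ and the shifted instructions, and it produces the configuration $\eta_u\geq0$.

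For each fixed member $h$ of the family, the shifted instructions are independent of $\eta_h$, and $\sum\eta_h=\sum\eta\geq\rho n$. So Lemma \ref{lem:bounded} applies conditionally on $\eta_h$. We obtain
$$\PP\big(\max u\leq e^{c_1n},\ \eta_u\geq0\big)\leq e^{-\sigma n}+e^{\sigma n}\cdot2e^{-2\sigma n}=3e^{-\sigma n}.$$
The proposition follows with $c=\min(c_1,\sigma/2)$. \qed

\appendix

\section{Proof of Lemma \ref{lem:entropy}}

Let $T_j=2^{1-j}AR^2$, and define
$$r_0=4R,\qquad r_{j+1}=r_j-\big\lfloor\sqrt{T_j/(9A)}\big\rfloor.$$
Then $r_j\geq2R$ for all $j$. Say that a subset of $\mathcal G$ has {\it level} $j$ if any two of its elements differ by at most $T_j$ on $Q_{r_j}$. The set $\mathcal G$ itself has level $0$.

Consider a subset of level $j$, with $T_j>T$, and fix an element $g_0$ of it. For any other element $g$, the difference $g-g_0$ is bounded by $T_j$ on $Q_{r_j}$, and its Laplacian is bounded by $1$. By \eqref{eq:grad}, it varies by at most $C\sqrt{T_j}$ between neighbors in $Q_{r_{j+1}}$. We can therefore divide $Q_{r_{j+1}}$ into at most $C(R/\sqrt{T_j})^d$ cells on each of which all these differences oscillate by at most $T_j/8$.

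Choose one site in each cell, and note which of eight intervals of length $T_j/4$ covering $[-T_j,T_j]$ contains the value of $g-g_0$ at that site. Two functions with the same list of intervals differ by at most $T_j/2$ on $Q_{r_{j+1}}$. A subset of level $j$ thus splits into at most $\exp(C(R/\sqrt{T_j})^d)$ subsets of level $j+1$.

We stop at the first $j$ with $T_j\leq T$, and form $\mathcal N$ by taking one element from each nonempty subset. The exponents form a geometric series, whose sum is at most $C(R/\sqrt T)^d$. \qed

\end{document}
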